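\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\gS}{g_{\mathbb S}}
\newcommand{\bg}{\bar g}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jz}{\langle z\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
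\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title[Generic Ricci flows in dimension three]{Generic Singularities of Three-Dimensional Ricci Flows at the First Singular Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study how the first singularity of a Ricci flow on a closed orientable three-manifold responds to perturbations of the initial metric. We prove that Type II singularities are not generic. More precisely, for a residual set of initial metrics, a flow that becomes singular either shrinks to a round point or forms finitely many nondegenerate neckpinches, with the profile found by Angenent and Knopf. No symmetry or curvature condition is imposed. The proof adapts the invariant cone method of Sun and Xue from mean curvature flow to a system that has no comparison principle.
\end{abstract}
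\maketitle

\section{Introduction}

In this paper, we apply the invariant cone method, developed by Sun and Xue \cite{SX1} for mean curvature flows, to a question about Ricci flows: can a Type II singularity in dimension three survive all small perturbations of the initial metric? We show that at the first singular time it cannot.

Let $M$ be a closed connected orientable three-manifold, and let $\Met(M)$ be the space of smooth metrics on $M$ with the $C^\infty$ topology. Each $g\in\Met(M)$ is the initial value of a maximal \emph{Ricci flow}
$$\partial_tg(t)=-2\Ric_{g(t)},\qquad t\in[0,T),\quad T=T(g)\in(0,\infty].$$
When $T<\infty$, the singularity is of \emph{Type I} if $(T-t)|\Rm|$ is bounded, and of \emph{Type II} otherwise. The \emph{singular set} $\cS$ consists of the points $x\in M$ where the scalar curvature $R(x,t)$ tends to infinity as $t\to T$.

Let $\gS$ be the round metric on $\Sp^2$ with scalar curvature $1$. We write
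$$\cC=\Sp^2\times\R,\qquad \cC_L=\Sp^2\times[-L,L],\qquad \bg=\gS+dz^2,\qquad \iota(\theta,z)=(-\theta,-z).$$
A point $x\in\cS$ is \emph{cylindrical} if $(M,(T-t)^{-1}g(t),x)$ converges smoothly, as $t\to T$, to $(\cC/G,\bg)$ with a base point on $\{z=0\}$. Here $G$ is either trivial or $\{1,\iota\}$. Put $\tau=-\log(T-t)$. A cylindrical point $x$ is \emph{nondegenerate} if for large $\tau$ there are immersions $\Phi_\tau:\cC_{L(\tau)}\to M$, with $L(\tau)\to\infty$ and $x\in\Phi_\tau(\cC_1)$, such that
\begin{equation}\label{EqProfile}
\frac{\Phi_\tau^*g(t)}{T-t}=dz^2+\Big(1+\frac{z^2-2}{4\tau}\Big)\gS+o\Big(\frac1\tau\Big)\quad\text{in }C^2_{\rm loc}.
\end{equation}

Our main results are the following.

\begin{theorem}\label{ThmTypeII}
For every $\bar T<\infty$, the set of metrics $g\in \Met(M)$ whose Ricci flow has a Type II singularity at a time $T(g)\le\bar T$ is nowhere dense.
\end{theorem}

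The next theorem describes the generic singularity.

\begin{theorem}\label{ThmMain}
There is a residual set $\cG\subset\Met(M)$ with the following property. If $g\in\cG$ and $T(g)<\infty$, then the singularity is of Type I, and one of the following holds.
\begin{enumerate}
\item The flow acquires positive sectional curvature and shrinks to a round point.
\item $\cS\ne M$, and every point of $\cS$ is a nondegenerate cylindrical point. There are finitely many points $x_1,\dots,x_N\in\cS$ such that each $x\in\cS$ satisfies $d_{g(t)}(x,x_i)=O(\sqrt{T-t})$ for some $i$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{CorBryant}
For $g\in\cG$, the Bryant soliton is not a blowup limit of the flow at the first singular time.
\end{corollary}

These statements concern the first singular time only. We do not treat the flow through singularities, and we do not claim that $\cG$ is open.

\subsection{Generic Ricci flows}
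Hamilton \cite[Section 3]{H2} described the degenerate neckpinch as the borderline between a dumbbell that pinches and one that becomes round. This picture led to the conjecture that Type II singularities in dimension three are not generic, which is supported by the numerical study of Garfinkle and Isenberg \cite{GI}. Both behaviors are known to occur in rotational symmetry. Angenent and Knopf \cite{AK1,AK2} constructed Type I neckpinches and derived the profile \eqref{EqProfile}. Type II singularities were constructed by Gu and Zhu \cite{GZ} and, with precise asymptotics, by Angenent, Isenberg and Knopf \cite{AIK}.

Without symmetry, the possible blowup limits are known from the work of Perelman \cite{P} and Brendle \cite{Br}. Bamler and Kleiner \cite{BK} proved that the flow depends continuously on the initial metric, even through singularities. Rigidity and uniqueness of cylindrical blowups were studied by Colding and Minicozzi \cite{CM} and by Fang and Li \cite{FL}. These results do not decide which singularities are generic, and we know of no earlier proof of Theorem \ref{ThmTypeII} or Theorem \ref{ThmMain}.

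The closest earlier results are for mean curvature flows. Sun and Xue perturbed away asymptotically conical singularities in \cite{SX1}, and studied the stability and genericity of nondegenerate cylindrical ones in \cite{SX2}. Sz\'ekelyhidi \cite{Sz} proved the analogue of Theorem \ref{ThmMain} for surfaces in $\R^3$. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} extended it to all times. The idea of removing a degenerate neck by exciting a low Hermite mode comes from this literature.

\subsection{The dynamics of a single flow}
The proof has two parts. The first is a dichotomy, which holds for every initial metric.

\begin{theorem}\label{ThmDichotomy}
Let $x$ be a cylindrical point. Then either $x$ is nondegenerate, or the flow has an exponential atlas $(\Phi_j)$, in the sense of Definition \ref{DefAtlas}, with $x\in\Phi_j(\cC_1)$ for all $j$.
\end{theorem}

Roughly speaking, the second alternative says that the rescaled flow converges to the cylinder exponentially in $\tau$ on a neck of length comparable to $\tau^2$. We call such a neckpinch \emph{degenerate}. The proof follows the scheme of Filippas and Kohn \cite{FK} and Merle and Zaag \cite{MZ} for semilinear heat equations, in polynomially weighted norms like those of Bricmont and Kupiainen \cite{BKu}. We also show that the flow is of Type I near a nondegenerate point.

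\subsection{The invariant cone}
The second part shows that degenerate neckpinches are rare. Here we take the main idea from \cite{SX1}. The difference of two nearby flows is trapped in a cone around the unstable modes of the singularity model. Since the model is noncompact, the equation is localized to a growing domain. The error from the boundary of this domain decays faster than any exponential, so a crude exponential bound on the difference is enough to absorb it.

In \cite{SX1}, both the crude bound and the entry into the cone come from positive solutions of a scalar equation. These are not available for Ricci flows. Moreover, the leading mode $\gS$ of the cylinder only shifts the singular time. We therefore use the second mode $z\gS$. We reach it by backward uniqueness, and we take the crude bound from \cite{BK}.

The mode $z\gS$ can move a neckpinch along the neck, so it need not destroy it. We compare two flows that \emph{both} have degenerate neckpinches. If the flows differ by $\eps$ in the cone and the neckpinches are at distance $\Delta$, then Proposition \ref{PropCone} gives
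$$\eps\le C\Delta^{1+\vartheta},\qquad \vartheta>0.$$
A neck is essentially one-dimensional, so the pigeonhole principle finishes the proof. This last step is a Sard-type count, as in \cite{FRS,CMS}.

\subsection{Organization of the paper}
In Section \ref{SLinear}, we study the linearized equation on the cylinder and its localization. In Section \ref{SAsym}, we prove Theorem \ref{ThmDichotomy} and describe the flow near a nondegenerate point. In Section \ref{SDyn}, we establish the cone property and prove the main theorems. Section \ref{SGeom} contains the postponed proofs of four geometric lemmas.

\section{The linearized equation on the cylinder}\label{SLinear}

In this section, we show that on a long neck the difference of two Ricci flows follows a fixed linear semigroup, up to a small error. Throughout, $\bg(t)=(1-t)\gS+dz^2$ is the shrinking cylinder and $\jz=(1+z^2)^{1/2}$. For a tensor $k$ on $\cC$, or on a stated subset of it, we put
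$$\|k\|_m=\sup\,\jz^{-4}\sum_{i\le m}|\nabla^ik|.$$
Unweighted norms are written $|k|_{C^m}$. A map close to the identity is measured by the norms of its displacement vector field.

\subsection{The DeTurck gauge}
Let $g(t)$ and $g'(t)$ be Ricci flows, and let $\varphi_t$ be local diffeomorphisms from the domain of $g$ to that of $g'$. Put
$$h=\varphi_t^*g'-g,\qquad W^k=(g+h)^{ij}\big(\Gamma_{ij}^k(g+h)-\Gamma^k_{ij}(g)\big).$$
We call $\varphi_t$ a \emph{DeTurck gauge} if $\partial_t\varphi_t=d\varphi_t(W)$. This means that its local inverses solve the harmonic map heat flow. Then $g+h$ is a Ricci--DeTurck flow with background $g$, that is,
\begin{equation}\label{EqDeTurck}
\partial_th=\Delta_{\rm Lich}h+h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h,
\end{equation}
with principal part $(g+h)^{ij}\nabla_i\nabla_jh$. If $\psi_t$ denotes the inverse of the flow of $-W$, then $\varphi_t=\varphi_0\circ\psi_t$ wherever $\psi_t$ is defined.

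Let $D_s(\theta,z)=(\theta,\mathrm e^{-s/2}z)$. For a tensor $h(t)$ on $\cC$, set
$$\hat h(s)=\mathrm e^{s}D_s^*h(1-\mathrm e^{-s}).$$
The equation $\partial_th=\Delta_{\rm Lich}h$ on $\bg(t)$ then becomes $\partial_s\hat h=\cL\hat h$, where
$$\cL k=\Delta k-\tfrac z2\nabla_{\partial_z}k+Vk,\qquad Vk=(\tr k_{\Sp})\gS-k_{\Sp},$$
and $k_\Sp$ is the restriction of $k$ to $T\Sp^2$.

\subsection{The Feynman--Kac formula}
The operator $\cL$ is self-adjoint for the weight $\mathrm e^{-z^2/4}$. It preserves four types of tensors: multiples of $\gS$, traceless tensors on $\Sp^2$, mixed tensors, and multiples of $dz^2$. On these, $V$ equals $1,-1,0,0$. The operator $\partial_z^2-\frac z2\partial_z$ has eigenvalues $0,-\frac12,-1,\dots$. The Laplacian of $\gS$ has eigenvalues $0,-1,-3,\dots$ on functions, and the rough Laplacian is at most $-\frac12$ on one-forms. Hence the nonnegative spectrum of $\cL$ is
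$$1:\ \gS;\qquad \tfrac12:\ z\gS;\qquad 0:\ H:=(z^2-2)\gS,\ \ dz^2,\ \ \theta_i\gS\ (i=1,2,3),$$
where $\theta_i$ are the first spherical harmonics. All other eigenvalues are at most $-\frac12$. We write the orthogonal decomposition as
$$k=b(k)\gS+a(k)z\gS+\al(k)H+\Pi_0k+\Pi_-k,$$
where $\Pi_0k$ lies in the span of $dz^2$ and the $\theta_i\gS$. These four modes are generated by dilations of $z$ and by M\"obius transformations of $\Sp^2$.

\begin{lemma}\label{LmDecay}
For $s\ge1$ and all $m$, we have $\|\mathrm e^{s\cL}\Pi_-k\|_m\le C_m\mathrm e^{-s/3}\|\Pi_-k\|_0$.
\end{lemma}

\begin{proof}
Let $X_s$ be the diffusion generated by $\Delta-\frac z2\partial_z$. Its $z$-coordinate is $\mathrm e^{-s/2}z$ plus a centered Gaussian of variance at most $2$. Since $V\le1$, the Feynman--Kac formula gives
$$|\mathrm e^{s\cL}k|(\theta,z)\le\mathrm e^{s}\,\mathbb E|k(X_s)|\le C\mathrm e^{s}(1+\mathrm e^{-2s}z^4)\|k\|_0.$$
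On $\{|z|\ge\mathrm e^{s/2}\}$, this is at most $C\mathrm e^{-s}\jz^4\|k\|_0$. On the other hand, $\mathrm e^{s\cL}$ followed by a compactly supported cutoff is a compact operator on the space of continuous tensors with $\|k\|_0<\infty$. So the essential spectral radius of $\mathrm e^{\cL}$ on this space is at most $\mathrm e^{-1}$. Eigenvectors in this space belong to the Gaussian $L^2$ space. Hence the spectral radius on the range of $\Pi_-$ is at most $\mathrm e^{-1/2}$. This proves the case $m=0$. Interior estimates give $\|\mathrm e^{\cL}k\|_m\le C_m\|k\|_0$, and the general case follows.
\end{proof}

We now fix $S$ so large that, with $A=\mathrm e^{S\cL}$,
\begin{equation}\label{EqS}
\lambda:=\mathrm e^{S/2}\ge100,\qquad \|A\Pi_-k\|_{21}\le\tfrac14\|\Pi_-k\|_0.
\end{equation}
We write $D=D_S$ and $t_S=1-\mathrm e^{-S}$. All constants below may depend on $S$.

The linearization $R'$ of the scalar curvature at $\bg$ satisfies $R'(u(z)\gS)=-u-2u''$. It is injective on the span of $\gS,z\gS,H$. Therefore
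\begin{equation}\label{EqVisible}
|b(k)|+|a(k)|+|\al(k)|\le C\sup_{\cC_1}|R'(k)|+C\|\Pi_0k+\Pi_-k\|_2.
\end{equation}

\subsection{The localization}

\begin{proposition}\label{PropLocal}
Let $m\in\{5,20\}$. There are $\dt_0>0$ and $C$ with the following property. Suppose that $\mathrm e^{-L/20}\le\dt\le\dt_0$, that $g(t)$ is a Ricci flow on $\cC_L\times[0,t_S]$, and that $h$ solves \eqref{EqDeTurck} there, with
$$|g(t)-\bg(t)|_{C^{m+4}}\le\dt,\qquad|h(0)|_{C^m}\le\dt,\qquad |h|\le B\le\dt_0.$$
Let $k$ be a tensor on $\cC$ that equals $h(0)$ on $\cC_L$. Then:
\begin{enumerate}
\item on $\cC_{L/2}$, for all $t\in[0,t_S]$,
$$\|h(t)\|_{m-1}+\|\psi_t-\id\|_{m-2}\le C\big(\|k\|_m+B\mathrm e^{-L/20}\big);$$
\item on $\cC_{L/2}$ for the first term, and on $\cC_{\lambda L/2}$ for the second,
$$\sup_{0\le s\le S}\|\hat h(s)-\mathrm e^{s\cL}k\|_2+\|\hat h(S)-Ak\|_{m+1}\le C\big(\dt\|k\|_m+B\mathrm e^{-L/20}\big).$$
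\end{enumerate}
\end{proposition}

\begin{proof}
The local derivative estimates for Ricci--DeTurck flows that are $C^0$-close to the background (see \cite{Si} and \cite[Appendix A]{BK}) bound $h$ on $\cC_{L-1}$ in $C^{m-1}$, and in $C^{m+2}$ for $t\ge t_S/2$. So we may regard \eqref{EqDeTurck} as a uniformly parabolic linear system
\begin{equation}\label{EqLinearSys}
\partial_th-\Delta_{\rm Lich}^{\bg(t)}h=c_2*\nabla^2h+c_1*\nabla h+c_0*h,
\end{equation}
with bounded coefficients of size $O(|g-\bg|_{C^2}+|h|_{C^1})$.

Let $u$ solve such a system on $\cC_\ell\times[0,t_S]$, with an additional source $f$. Suppose that the local $C^{2,1/2}$ norms of $u(0)$ and the local parabolic H\"older norms of $f$ are at most $X\jz^p$, where $p\in\{0,4\}$. Then
\begin{equation}\label{EqWeighted}
|u|+|\nabla u|+|\nabla^2u|\le CX\jz^p+C\mathrm e^{|z|-\ell}\sup|u|\qquad\text{on }\cC_{\ell-3}.
\end{equation}
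To see this, cut off $u$ in the region $\ell-2\le|z|\le\ell-1$, and extend the coefficients to $\cC$. By local Schauder estimates, the cutoff creates a source of size $C(\sup|u|+X\ell^p)$ supported in that region. Global Schauder estimates hold with any weight whose logarithm has bounded derivatives, as one sees by conjugating the operator. Use the weight $\cosh z$ for the new source, and the weight $\jz^p$ for $u(0)$ and $f$. Since $\ell^p\mathrm e^{|z|-\ell}\le C\jz^p$, we obtain \eqref{EqWeighted}. Higher derivatives are then bounded by local Schauder estimates.

Apply this to $u=h$. Taking $p=4$ gives the bound for $h$ in (1) on $\cC_{0.9L}$. Taking $p=0$ shows that $h$ and its derivatives are $O(\dt)$ there. The bound for $\psi_t$ follows by integrating $W=O(|h|+|\nabla h|)$. Also, the coefficients in \eqref{EqLinearSys} are $O(\dt)$ on $\cC_{0.9L}$.

Let $k(t)$ be the solution of $\partial_tk=\Delta_{\rm Lich}^{\bg(t)}k$ on $\cC$ with $k(0)=k$. Apply \eqref{EqWeighted} to $u=h-k(t)$ on $\cC_{0.8L}$. Here $u(0)=0$, and the right side of \eqref{EqLinearSys} is a source with $X=C\dt(\|k\|_m+B\mathrm e^{-L/20})$. On $\cC_{0.6L}$, the last term of \eqref{EqWeighted} is at most $CL^4\mathrm e^{-L/5}X/\dt\le CX$. Interior estimates near $t=t_S$ and rescaling give (2).
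\end{proof}

The next two lemmas provide the gauges to which we apply this proposition. They are proved in Section \ref{SGeom}. Let $\cU\subset\Met(M)$ be a set with uniform bounds on curvature and injectivity radius, and let $\bar T<\infty$. We call a flow \emph{admissible} if it starts in $\cU$ and has $T\le\bar T$.

\begin{lemma}\label{LmPersist}
For each $\dt>0$ there is $\dt'>0$ such that the following holds for admissible flows. If $\rho\le\dt'$ and $\Phi:\cC_L\to M$ is an immersion with $|\rho^{-1}\Phi^*g(t_0)-\bg|_{C^5}\le\dt'$, then
$$|\rho^{-1}\Phi^*g(t_0+\rho t)-\bg(t)|_{C^3}\le\dt\quad\text{on }\cC_{L-1}$$
for all $t\in[0,t_S]$ with $t_0+\rho t<T$.
\end{lemma}

\begin{lemma}\label{LmGauge}
There is $\dt_1>0$ such that the following holds. Let $g,g'$ be Ricci flows on $\cC_{L+3}\times[0,t_S]$ that are $\dt_1$-close to $\bg(t)$ in $C^3$. Then there is a DeTurck gauge by embeddings $\varphi_t:\cC_L\to\cC_{L+3}$ with $\varphi_0=\id$ and $|h|\le\dt_0$. If $g$ and $g'$ are $\iota$-invariant, then $\varphi_t$ commutes with $\iota$.
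\end{lemma}

\section{The asymptotic behavior at a cylindrical point}\label{SAsym}

In this section, we fix one flow with $T<\infty$. In Section \ref{SSCharts}, we turn the flow on a neck into a discrete dynamical system. We use it to prove Theorem \ref{ThmDichotomy} in Section \ref{SSDichotomy}, and to follow the points near a nondegenerate neckpinch in Section \ref{SSNondeg}.

\subsection{The propagation of charts}\label{SSCharts}
Put
$$\sigma(k)=\|\Pi_0k\|_{20}+\|\Pi_-k\|_{20},\qquad N(k)=|b(k)|+|a(k)|+|\al(k)|+\sigma(k).$$
The norm $N$ is equivalent to $\|\cdot\|_{20}$. A \emph{chart of size $n$}, at time $t_0$ and scale $\rho$, consists of an immersion $\Phi:\cC_{2L}\to M$, where $L=n^{-1/8}$, and a tensor $k$ on $\cC$ such that
$$N(k)\le n,\qquad \rho^{-1}\Phi^*g(t_0)-\bg=k\ \text{ on }\cC_{2L}.$$
Note that $|k|_{C^{20}}\le Cn^{1/2}$ on $\cC_{2L}$.

\begin{lemma}\label{LmStep}
There are $n_*>0$ and $C_1$ with the following property. Let $(\Phi,k)$ be a chart as above, with $n,\rho\le n_*$ and $t_0+\rho t_S<T$. Then there are an embedding $\Theta:\cC_{20L}\to\cC$ and a tensor $k^+$ on $\cC$ such that $\Phi^+=\Phi\circ D\circ\Theta$ satisfies
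$$\lambda^2\rho^{-1}(\Phi^+)^*g(t_0+\rho t_S)-\bg=k^+\quad\text{on }\cC_{10L}.$$
Writing $b,b^+$ for $b(k),b(k^+)$, and so on, we have:
\begin{enumerate}
\item $|b^+-\lambda^2b|+|a^+-\lambda a|+|\al^+-\al|\le C_1n^{3/2}$ and $\sigma^+\le\frac14\sigma+C_1n^{3/2}$;
\item $\|\Theta-\id\|_{10}\le Cn$, and $\|\rho^{-1}\Phi^*g(t_0+\rho t)-\bg(t)\|_{10}\le Cn$ on $\cC_{L/3}$ for $t\in[0,t_S]$;
\item if $|b|+|a|+\sigma\le\eta n$, then $\al^+=\al-4S\al^2+O\big((\eta+n^{1/2})n^2\big)$.
\end{enumerate}
If a point $x$ of $\Phi(\cC_0)$ is given, we can arrange that $x\in\Phi^+(\cC_0)$. Alternatively, if $\Phi$ and $k$ are $\iota$-invariant, we can arrange that $\Theta$ commutes with $\iota$ and that $k^+$ is $\iota$-invariant.
\end{lemma}

\begin{proof}
Lemmas \ref{LmPersist} and \ref{LmGauge} give a DeTurck gauge between the background $\bg(t)$ and the flow $\rho^{-1}\Phi^*g(t_0+\rho t)$. Apply Proposition \ref{PropLocal} with $m=20$, $\dt=Cn^{1/2}$ and $B=\dt_0$. It gives
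$$\|\hat h(S)-Ak\|_{21}\le Cn^{3/2}\quad\text{on }\cC_{50L}.$$

Next we remove the modes $\Pi_0k$. Let $\Xi(\theta,z)=(\mu(\theta),(1+c)z+c')$, where $\mu$ is a M\"obius transformation. Choose $\mu$ and $c$ with $|\mu-\id|+|c|\le C\sigma$ so that
$$\Xi^*\bg-\bg=-\Pi_0k+O(\sigma^2).$$
This tensor is independent of $z$. Set $\Theta=D^{-1}\circ\psi_{t_S}\circ D\circ\Xi$. By Proposition \ref{PropLocal}(1), a translation $c'=O(n)$ keeps $x$ at $z=0$. In the $\iota$-invariant case, we take $\mu=\id$ and $c'=0$.

On $\cC_{20L}$, the map $\Xi$ moves points by $O(n^{7/8})$. So there
$$\Xi^*(\bg+\hat h(S))-\bg=Ak-\Pi_0k+e,\qquad\|e\|_{20}\le Cn^{3/2}.$$
We define $k^+$ by cutting off $e$ outside $\cC_{10L}$. Now (1) follows from \eqref{EqS}, and (2) follows from Proposition \ref{PropLocal}(1).

For (3), write the rescaled form of \eqref{EqDeTurck} as
$$\partial_s\hat h=\cL\hat h+Q(\hat h)+O(|\hat h|_{C^2}^3),$$
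where $Q$ is a quadratic form in the $2$-jet. For a metric $p(z)dz^2+q(z)\gS$, the spherical part of the Ricci--DeTurck flow is
$$\partial_tq=\frac{q_{zz}}p-1-\frac{q_z^2}{pq}.$$
Hence $Q(u(z)\gS)$ is $-u_z^2\gS$ plus a multiple of $dz^2$. Since $(z^2-2)_z^2=4(z^2-2)+8$, we get $\al(Q(H))=-4$.

By Proposition \ref{PropLocal}(2), $\|\hat h(s)-\al H\|_2\le C(\eta+n^{1/2})n$ on $\cC_{L/2}$. Pair the equation with $H\mathrm e^{-z^2/4}$, cut off at $|z|=L/4$, and integrate over $s\in[0,S]$. The cutoff costs $O(\mathrm e^{-L})$, and the cubic term costs $O(n^{5/2})$. So the $H$-coefficient of $\hat h(S)$ is $\al-4S\al^2+O((\eta+n^{1/2})n^2)$.

Finally, $\Xi^*\bg-\bg$ has no $H$-component, and translations do not change the $H$-coefficient of $\al H$. Since $\mu-\id$ and $c$ are $O(\eta n)$, the map $\Xi$ changes the $H$-coefficient by $O((\eta+n^{1/2})n^2)$. This proves (3).
\end{proof}

\subsection{The dichotomy}\label{SSDichotomy}
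Let $t_j=T-\mathrm e^{-jS}$.

\begin{definition}\label{DefAtlas}
An \emph{exponential atlas} with group $G$ is a sequence of $G$-invariant maps $\Phi_j:\cC_{4j^2}\to M$, $j\ge J$, that induce embeddings of $\cC_{4j^2}/G$ and satisfy:
\begin{enumerate}
\item $|\mathrm e^{jS}\Phi_j^*g(t_j+\mathrm e^{-jS}t)-\bg(t)|_{C^{10}}\le2^{-j}$ for $t\in[0,t_S]$;
\item $\Phi_{j+1}=\Phi_j\circ D\circ\Theta_j$, where $\Theta_j$ is a $G$-equivariant embedding with $|\Theta_j-\id|_{C^{10}}\le2^{-j}$.
\end{enumerate}
\end{definition}

We will use twice the following fact. If $G=\{1,\iota\}$, then every embedded $\RP^2$ in $\cC/G$ meets the core $\cC_0/G$. Indeed, the complement of the core embeds in $\R^3$.

\begin{proof}[Proof of Theorem \ref{ThmDichotomy}]
{\bf Step 1: The iteration.} Fix $\bar n\ll n_*$ and $n_0\ll\bar n$. For $j_0$ large, there is a $G$-invariant chart of size $n_0$, embedded modulo $G$, at time $t_{j_0}$ and scale $\mathrm e^{-j_0S}$, with $x\in\Phi_{j_0}(\cC_1)$. If $G$ is trivial, we take $x\in\Phi_{j_0}(\cC_0)$ and keep this property in Lemma \ref{LmStep}. Otherwise we keep the $\iota$-invariance.

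Iterating the lemma gives charts $(\Phi_j,k_j)$ at times $t_j$. We define their sizes by
$$n_j=|b_j|+|a_j|+|\al_j|+s_j,\qquad s_{j+1}=\tfrac14s_j+C_1n_j^{3/2},$$
where $s_{j_0}$ is chosen so that $n_{j_0}=n_0$. Then $\sigma_j\le s_j$ and $n_j/5\le n_{j+1}\le2\lambda^2n_j$. So the new chart is long enough, and the iteration continues as long as $n_j\le\bar n$.

The set $\Phi_j(\cC_1)$ stays at bounded distance from $x$ in the metric $\mathrm e^{jS}g(t_j)$. This is clear if $G$ is trivial. Otherwise, suppose that the projective plane $\Phi_j(\cC_0)$ meets the ball of radius $10$ about $x$. Then $\Phi_{j+1}(\cC_0)$ lies in a ball of fixed radius about $x$. Since $x$ is cylindrical and $j_0$ is large, this ball lies in a region almost isometric to a piece of $\cC/G$, with $x$ near the core. So $\Phi_{j+1}(\cC_0)$ meets the core, and hence the ball of radius $10$.

It follows that $\sup_{\Phi_j(\cC_1)}|\mathrm e^{-jS}R(\cdot,t_j)-1|\le\eps_j$, where $\eps_j\to0$ and all $\eps_j$ are small when $j_0$ is large. By \eqref{EqVisible},
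$$n_j\le C(\eps_j+s_j).$$
If $n_i\le\bar n$ for $i\le j$, then $s_{j+1}\le n_0+2C_1\bar n^{3/2}$, and hence $n_{j+1}\le\bar n$. So the iteration never stops. The same inequality gives $\limsup n_j\le C(\limsup n_j)^{3/2}$, so $n_j\to0$.

The value of $|z|$ at $x$ is bounded, and at each step it is multiplied by $\lambda$ up to $o(1)$. It therefore tends to $0$.

{\bf Step 2: The dominant mode.} Let $U_j=|b_j|+|a_j|$. We have
$$U_{j+1}\ge\lambda U_j-o(n_j),\qquad\al_{j+1}=\al_j+o(n_j),\qquad s_{j+1}=\tfrac14s_j+o(n_j).$$
Fix $\eta>0$. If $U_j\ge\eta(|\al_j|+s_j)$ for some large $j$, this inequality persists and $U_j$ grows geometrically. That is impossible, so $U_j=o(n_j)$.

Suppose that $|\al_j|<s_j$ for all large $j$. Then $n_j\le3s_j$ and $s_{j+1}\le s_j/3$ for large $j$, so $n_j\le C3^{-j}$. By Lemma \ref{LmStep}(2), the restrictions of the $\Phi_j$ to $\cC_{4j^2}$ form an exponential atlas for large $j$.

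Otherwise $|\al_j|\ge s_j$ for arbitrarily large $j$. Whenever this holds,
$$\frac{s_{j+1}}{|\al_{j+1}|}\le\frac13\frac{s_j}{|\al_j|}+o(1).$$
Hence $s_j=o(|\al_j|)$. By Lemma \ref{LmStep}(3), $1/\al_{j+1}-1/\al_j\to4S$. Therefore
\begin{equation}\label{EqNeutral}
\al_j=\frac{1+o(1)}{4jS},\qquad N(k_j-\al_jH)=o(\al_j),\qquad n_j=(1+o(1))\al_j.
\end{equation}
For $\tau=jS+s$ with $0\le s<S$, set $\Phi_\tau=\Phi_j\circ\psi_{1-\mathrm e^{-s}}\circ D_s$. Then Proposition \ref{PropLocal}(2) gives \eqref{EqProfile}.
\end{proof}

\subsection{The neighborhood of a nondegenerate point}\label{SSNondeg}
At a nondegenerate point, \eqref{EqProfile} shows that $(T-t)R(x,t)-1$ is comparable to $-1/\tau$. So the first case of Step 2 is excluded, and \eqref{EqNeutral} holds.

\begin{proposition}\label{PropNondeg}
A nondegenerate point $x$ has a neighborhood $\mathcal O$ with the following properties.
\begin{enumerate}
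\item On $\mathcal O$, for $t$ close to $T$, we have $0<R\le2/(T-t)$, and the least eigenvalue of $\Ric$ is at most $R/10$.
\item Each $y\in\mathcal O\cap\cS$ satisfies $d_{g(t)}(x,y)=O(\sqrt{T-t})$.
\item $\mathcal O\not\subset\cS$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $K$ large and then $J$ large, and let $\mathcal O$ be the image under $\Phi_J$ of the interior of $\cC_K$. For $y\in\mathcal O$, choose a preimage $q_J$. Put $q_{j+1}=(D\circ\Theta_j)^{-1}(q_j)$ as long as $q_j\in\cC_K$, so that $\Phi_j(q_j)=y$. If $q_j\in\cC_K$ for all $j$, then the conclusions of (1) and (2) hold at $y$ by Lemma \ref{LmStep}(2).

Otherwise, let $j$ be the first index with $q_j\notin\cC_K$. This case occurs, for instance, when $|z(q_J)|=K/2$. We show that (1) holds at $y$ and that $y\notin\cS$, which proves the proposition.

Put $\zeta=z(q_j)$, $\al=\al_j$ and $\rho=\mathrm e^{-jS}$, so that $K<|\zeta|\le2\lambda K$. Translate the chart by $\zeta$. By \eqref{EqNeutral}, its tensor becomes
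$$\al(\zeta^2\gS+2\zeta z\gS+H)+o(\al),$$
where $o(\al)$ refers to $J\to\infty$ with $K$ fixed. Let $\bar b=(1+o(1))\al\zeta^2$ be its $\gS$-coefficient. Replace the scale $\rho$ by $\rho'=(1+\bar b)\rho$, and dilate $z$ by $(1+\bar b)^{1/2}$. We obtain a chart of size $m_0=8|\zeta|\al$, with $y$ at $z=0$, whose coefficients satisfy
$$|b|\le m_0^{3/2},\qquad|a|+|\al(k)|+\sigma\le m_0/2.$$
The corresponding shrinking cylinder becomes extinct at $T'=t_j+\rho'=T+\bar b\rho>T$.

Now iterate Lemma \ref{LmStep}, keeping $y$ at $z=0$, with sizes $m_i=(2\lambda)^im_0$. The $i$-th chart is at time $T'-\lambda^{-2i}\rho'$. We continue while this time is less than $T$, which implies
$$\lambda^{2i}\le3/(\al\zeta^2).$$
Since $2\le\lambda^{1/2}$, this gives $m_i\le C(K)\al^{1/4}$, which is small. We check that $m_i$ is a valid size. The bound $|a|+|\al(k)|+\sigma\le m_i/2$ is preserved by Lemma \ref{LmStep}(1). Since $(2\lambda)^{3/2}\le\lambda^2/2$, the $\gS$-coefficient of the $i$-th chart is at most
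$$\lambda^{2i}\Big(m_0^{3/2}+C_1\sum_{l<i}\lambda^{-2l}m_l^{3/2}\Big)\le C\lambda^{2i}m_0^{3/2}\le C\lambda^im_0^{1/2}m_i\le CK^{-1/2}m_i.$$
This is at most $m_i/2$ for $K$ large.

So the iteration reaches the last step before $T$. By Lemma \ref{LmPersist}, for all $t\in[t_j,T)$ the flow at $y$ is close to a cylinder that becomes extinct at $T'$. In particular, $R(y,t)\le2/(T'-t)$, which is bounded and at most $2/(T-t)$.
\end{proof}

\section{The dynamics near a degenerate neckpinch}\label{SDyn}

In this section, we compare two flows that have exponential atlases. Section \ref{SSStab} recalls the global estimate that controls the boundary error. Section \ref{SSCone} proves the cone property, and Section \ref{SSGeneric} produces initial perturbations that enter the cone. The main theorems are proved in Section \ref{SSProof}.

\subsection{The global stability estimate}\label{SSStab}
We use the strong stability theorem of Bamler and Kleiner for smooth compact flows. Its canonical neighborhood hypothesis holds uniformly for admissible flows, after a fixed rescaling, by Perelman's theorem.

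\begin{theorem}[{\cite[Theorem 1.7]{BK}}]\label{ThmBK}
There are $E\ge1$ and $C_2$, depending only on $\cU$ and $\bar T$, with the following property. Let $g$ and $g'$ be time translates of admissible flows, both smooth on $[t',t'']$. Suppose that
$$|g'(t')-g(t')|_{g(t')}\le\eta\,(1+|\Rm_{g(t')}|)^E\quad\text{on }M.$$
Then there is a DeTurck gauge by embeddings $\varphi_t$, with $\varphi_{t'}=\id$, on an open subset of $M\times[t',t'']$ that contains $\{C_2\eta(1+|\Rm_g|)^E<1\}$. It satisfies
$$|\varphi_t^*g'(t)-g(t)|_{g(t)}\le C_2\eta\,(1+|\Rm_{g(t)}|)^E.$$
\end{theorem}

In the notation of \cite{BK}, our $\eta$ is a fixed multiple of $r^{2E}$. The theorem applies regardless of what other singularities form at time $T$.

\subsection{The preservation of the cone}\label{SSCone}
If $G$ is trivial, put $Z=z\gS$ and $\lambda_G=\lambda$. If $G=\{1,\iota\}$, the mode $z\gS$ is not invariant, and we put $Z=H$ and $\lambda_G=1$.

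For a $G$-invariant tensor $d$, let $v(d)$ be the sum of the absolute values of its coefficients along $\gS$ and $Z$. Let $w(d)$ be the sum of the absolute values of its other coefficients in the nonnegative spectrum, plus $\|\Pi_-d\|_5$. Then $v+w$ is equivalent to $\|\cdot\|_5$, and by \eqref{EqS},
$$v(Ad)\ge\lambda_Gv(d),\qquad w(Ad)\le w(d).$$
By \eqref{EqVisible}, we can fix $\kappa_0\in(0,1)$ such that
\begin{equation}\label{EqConeVisible}
w(d)\le\kappa_0v(d)\quad\Longrightarrow\quad\|d\|_5\le C\sup_{\cC_1}|R'(d)|.
\end{equation}
The left side of \eqref{EqConeVisible} defines our cone.

\begin{proposition}\label{PropCone}
There are $\kappa,\vartheta>0$, $C$ and $J_0$, depending only on $\cU$ and $\bar T$, with the following property. Let $g,g'$ be admissible flows, and translate $g'$ in time so that their singular times agree. Suppose that they have exponential atlases $(\Phi_j)_{j\ge J}$ and $(\Phi'_j)_{j\ge J}$ with the same group $G$, where $J\ge J_0$ and $\Phi_J(\cC_1)\subset\Phi_J'(\cC_2)$. Suppose that there are numbers $a,b$, with $0<\eps:=|a|+|b|\le2^{-J}$, such that
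\begin{align}
\big\|\mathrm e^{JS}\Phi_J^*(g'(t_J)-g(t_J))-aZ-b\gS\big\|_5&\le\kappa\eps&&\text{on }\cC_{3J^2},\label{EqInit1}\\
|g'(t_J)-g(t_J)|_{g(t_J)}&\le J^5\eps(1+|\Rm_{g(t_J)}|)&&\text{on }M.\label{EqInit2}
\end{align}
Then $G$ is trivial. Moreover, if $y\in\bigcap_j\Phi_j(\cC_1)$ and $y'\in\bigcap_j\Phi_j'(\cC_1)$, then
$$\eps\le C\Delta^{1+\vartheta},$$
where $\Delta$ is the distance in $\cC$ between the preimages of $y$ and $y'$ under $\Phi_J'$.
\end{proposition}

\begin{proof}
We construct $G$-invariant maps $\Psi_j:\cC_{2j^2}\to M$, embedded modulo $G$, and $G$-invariant tensors $d_j$ on $\cC$, such that
$$d_j=\mathrm e^{jS}\big(\Psi_j^*g'(t_j)-\Phi_j^*g(t_j)\big)\quad\text{on }\cC_{2j^2}.$$
Write $v_j=v(d_j)$ and $w_j=w(d_j)$. We start with $\Psi_J=\Phi_J$, and define $d_J$ by adding to $aZ+b\gS$ a cutoff of the error in \eqref{EqInit1}. For $\kappa$ small, $v_J\ge\eps/2$ and $w_J\le\kappa_0v_J/2$.

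The inductive hypothesis is
\begin{equation}\label{EqInduction}
\|d_j\|_5\le C_32^{-j},\qquad w_j\le\kappa_0v_j,\qquad v_j\ge\eps/4.
\end{equation}
The constant $C_3$ is determined in Step 3, and $J_0$ is chosen afterwards.

{\bf Step 1: The recursion.} We compare the two flows on $\cC_{j^2}$, for $t\in[t_j,t_{j+1}]$, at the scale $\mathrm e^{-jS}$. In this region $|\Rm_g|\le C\mathrm e^{jS}$. So, by \eqref{EqInit2}, the bound in Theorem \ref{ThmBK} is at most
$$\beta_j:=CJ^5\eps\,\mathrm e^{ESj}.$$

As long as $\beta_j\le\dt_0$, we use the global gauge $\varphi_t$ of that theorem, started at time $t_J$, and we have $\Psi_j=\varphi_{t_j}\circ\Phi_j$. Once $\beta_j>\dt_0$, we use the local gauge of Lemma \ref{LmGauge} between the rescalings of $\Phi_j^*g$ and $\Psi_j^*g'$. That lemma applies by \eqref{EqInduction} and Lemma \ref{LmPersist}. In both cases we get a solution $h$ of \eqref{EqDeTurck} with $h(0)=d_j$ and
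$$|h|\le B:=\min\{\beta_j,\dt_0\}.$$

Apply Proposition \ref{PropLocal} with $m=5$, $L=j^2$ and $\dt=Cj^82^{-j}$. The boundary error is small relative to $\eps$, because
$$B\mathrm e^{-j^2/20}\le CJ^5\eps\,\mathrm e^{ESj-j^2/20}\le2^{-j}\eps\qquad\text{for }j\ge J\ge J_0.$$
Set $\Psi_{j+1}=\Psi_j\circ\psi_{t_S}\circ D\circ\Theta_j$. For the global gauge, this equals $\varphi_{t_{j+1}}\circ\Phi_{j+1}$. The new difference is $\Theta_j^*\hat h(S)$, and
$$\|\Theta_j^*\hat h(S)-\hat h(S)\|_5\le C2^{-j}\|\hat h(S)\|_6.$$
After cutting off the error, we obtain $d_{j+1}$ with
\begin{equation}\label{EqRecursion}
v(d_{j+1}-Ad_j)+w(d_{j+1}-Ad_j)\le\eta_jv_j,\qquad\eta_j=Cj^82^{-j}.
\end{equation}
Proposition \ref{PropLocal}(1) also gives
\begin{equation}\label{EqDrift}
|\psi_{t_S}-\id|\le Cv_j\quad\text{on }\cC_1.
\end{equation}

{\bf Step 2: The cone.} By \eqref{EqRecursion},
$$v_{j+1}\ge\lambda_G(1-\eta_j)v_j,\qquad\frac{w_{j+1}}{v_{j+1}}\le\frac{w_j/v_j+\eta_j}{1-\eta_j}.$$
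The sum $\sum_{j\ge J_0}\eta_j$ is as small as we wish. Hence the last two conditions in \eqref{EqInduction} persist, and
\begin{equation}\label{EqGrowth}
v_j\ge\tfrac12\lambda_G^{\,j-i}v_i\qquad\text{for }J\le i\le j.
\end{equation}

{\bf Step 3: The upper bound.} Suppose that $d_j$ has been constructed, and that
\begin{equation}\label{EqPosition}
\Psi_j(\cC_1)\subset\Phi_j'(\cC_{10}).
\end{equation}
By Definition \ref{DefAtlas}, both $\mathrm e^{jS}\Phi_j^*g(t_j)$ and $\mathrm e^{jS}\Psi_j^*g'(t_j)$ then have scalar curvature $1+O(2^{-j})$ on $\cC_1$. The tensor $d_j$ is small, by the previous step of the induction. Subtracting the two curvatures gives
$$\sup_{\cC_1}|R'(d_j)|\le C2^{-j}+C(2^{-j}+\|d_j\|_5)\|d_j\|_5.$$
By \eqref{EqConeVisible}, $\|d_j\|_5\le C_32^{-j}$ for a fixed constant $C_3$. Thus the induction continues as long as \eqref{EqPosition} holds, and then
\begin{equation}\label{EqSqueeze}
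\tfrac14\lambda_G^{\,j-J}\eps\le v_j\le C2^{-j}.
\end{equation}

{\bf Step 4: The position of the neckpinches.} Suppose first that $G=\{1,\iota\}$. If \eqref{EqPosition} holds for $j$, then
$$\Psi_{j+1}(\cC_1)\subset\Psi_j(\cC_1)\subset\Phi'_{j+1}(\cC_{11\lambda}).$$
The projective plane $\Psi_{j+1}(\cC_0)$ must meet the core $\Phi'_{j+1}(\cC_0)$. Since $\cC_1$ has diameter less than $5$, \eqref{EqPosition} holds for $j+1$. So \eqref{EqSqueeze} holds for all $j$, contradicting $\eps>0$.

Now let $G$ be trivial. Put $y_j=\Psi_j(\Phi_j^{-1}(y))$, so that $y_J=y$. Let $\Delta_j$ be the distance between $y_j$ and $y'$ in the chart $\Phi'_j$. If $\Delta_j\le1$, then \eqref{EqPosition} holds. We have $y_{j+1}=\Psi_j(\psi_{t_S}(\Phi_j^{-1}(y)))$, and the transition from $\Phi_j'$ to $\Phi'_{j+1}$ has Lipschitz constant $\lambda(1+C2^{-j})$. So \eqref{EqDrift} gives
$$\Delta_{j+1}\le\lambda(1+C2^{-j})(\Delta_j+Cv_j).$$
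Summing, and using \eqref{EqGrowth} and \eqref{EqSqueeze}, we find
$$\Delta_j\le2\lambda^{j-J}\Delta+C\sum_{i<j}\lambda^{j-i}v_i\le2\lambda^{j-J}\Delta+Cj2^{-j}.$$
Hence \eqref{EqSqueeze} holds for every $j\ge J$ with $\lambda^{j-J}\Delta\le\frac14$. In particular $\Delta>0$. If $\Delta>\frac14$, there is nothing to prove. Otherwise, the largest such $j$ gives
$$\eps\le C(2\lambda)^{-(j-J)}\le C\Delta^{1+\vartheta},\qquad\vartheta=\frac{\log2}{\log\lambda}.\qedhere$$
\end{proof}

\subsection{Generic perturbations}\label{SSGeneric}
For a symmetric $2$-tensor $\xi$ on $M$, let $\xi(t)$ be the derivative at $a=0$ of the Ricci flow starting from $g+a\xi$.

\begin{lemma}\label{LmDense}
For $0<t'<T(g)$, the range of the map $\xi\mapsto\xi(t')$ is dense in $C^5$.
\end{lemma}

\begin{proof}
Let $\tilde\xi(t)$ solve $\partial_t\tilde\xi=\Delta_{\rm Lich}\tilde\xi$ with initial value $\xi$. Linearizing the DeTurck gauge shows that $\xi(t')-\tilde\xi(t')$ is the Lie derivative of $g(t')$ along some vector field $X$. By diffeomorphism invariance, this Lie derivative is produced by the Lie derivative of $g$ along $X$. So the range contains every $\tilde\xi(t')$.

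Suppose that a distribution annihilates all the $\tilde\xi(t')$. Solve the adjoint equation backward in time from this distribution. The solution is smooth for $t<t'$ and vanishes at $t=0$. By backward uniqueness for parabolic equations on a closed manifold \cite{LM}, it vanishes for all $t<t'$. So the distribution is zero, and the lemma follows from the Hahn--Banach theorem.
\end{proof}

The function $T:\Met(M)\to(0,\infty]$ is lower semicontinuous. Its points of continuity therefore form a residual set $\cG_0$.

\begin{theorem}\label{ThmMeager}
The set of $g\in\cG_0$ with $T(g)<\infty$ whose flow has an exponential atlas is meager.
\end{theorem}

\begin{proof}
Fix $G$ and $J_1$. Let $\cA$ be the set of pairs $(g,(\Phi_j)_{j\ge J_1})$, where $g\in\cG_0$, $T(g)<\infty$, and $(\Phi_j)$ is an exponential atlas with group $G$. With the product of the $C^\infty$ topologies, $\cA$ is second countable. It is thus enough to show that each element $(g^\circ,(\Phi_j^\circ))$ has a neighborhood $\cN$ whose projection to $\Met(M)$ is nowhere dense.

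{\bf Step 1: The direction of the perturbation.} Take $\cU$ to be a small neighborhood of $g^\circ$, and let $\bar T=T(g^\circ)+1$. Fix a large $J\ge\max\{J_0,J_1\}$, and put $t^\circ=T(g^\circ)-\mathrm e^{-JS}$. Let $\chi(z)$ be an even cutoff, equal to $1$ on $\cC_{3J^2}$ and supported inside $\cC_{4J^2}$. By Lemma \ref{LmDense}, choose $\xi$ such that, along the flow of $g^\circ$, the tensor $\xi(t^\circ)$ is as close as we need in $C^5(M)$ to
$$\mathrm e^{-JS}(\Phi_J^\circ)_*(\chi Z).$$

Suppose that the projection of $\cN$ is dense in an open set. That set contains a segment $\{g_1+a\xi:0\le a\le a_0\}$, and we may take $a_0$ as small as we like. Given an integer $K\ge1$, choose $K+1$ elements of $\cN$ whose metrics are very close to the points $g_1+(ia_0/K)\xi$, $0\le i\le K$.

Let $g,g'$ be two of these, with indices $i\ne i'$. Put
$$a=(i'-i)a_0/K,\qquad T'-T=T(g')-T(g),\qquad b=-\mathrm e^{JS}(T'-T).$$
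Since $T$ is continuous at $g^\circ$, the time $t_J=T(g)-\mathrm e^{-JS}$ is close to $t^\circ$, and $T'-T$ is small. By smooth dependence on the initial metric,
$$g'(t_J+T'-T)-g(t_J)=a\,\xi(t^\circ)+2b\,\mathrm e^{-JS}\Ric_{g^\circ(t^\circ)}+o(|a|+|b|)$$
in $C^5(M)$. The error is as small as we wish, relative to $|a|+|b|$, once $\cN$ and $a_0$ are small and the approximations are close enough for the given $K$.

We have $2(\Phi_J^\circ)^*\Ric_{g^\circ(t^\circ)}=\gS+O(2^{-J})$ in $C^5$, and $|\chi Z|\le CJ^4$. Also $\Phi_J$ and $\Phi_J'$ are close to $\Phi_J^\circ$. Hence all hypotheses of Proposition \ref{PropCone} hold, with $\eps\ge a_0/K$. If $G$ is nontrivial, this is already a contradiction.

{\bf Step 2: The count.} Let $G$ be trivial. Fix $\theta_0\in\Sp^2$, and let $\gamma(s)=\Phi_J^\circ(\theta_0,s)$ for $|s|\le1$. For an element of $\cN$, let $z_j$ be the $z$-coordinate of the chart $\Phi_j$. There is an interval $I_J$ that $z_J\circ\gamma$ maps onto $[-\frac12,\frac12]$. Since $|z_{j+1}-\lambda z_j|\le2^{-j}$, we find nested compact intervals $I_j$ that $z_j\circ\gamma$ maps onto $[-\frac12,\frac12]$. A point $s$ of their intersection satisfies $\gamma(s)\in\bigcap_{j\ge J}\Phi_j(\cC_1)$.

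Among our $K+1$ elements, two have parameters with $|s-s'|\le2/K$. For these two, $\Delta\le4/K$, and Proposition \ref{PropCone} gives
$$a_0/K\le C(4/K)^{1+\vartheta}.$$
This is false for large $K$.
\end{proof}

\subsection{Proof of the main theorems}\label{SSProof}
Call a flow \emph{spherical} if it has positive sectional curvature at some time. By Hamilton's theorem \cite{H1}, such a flow shrinks to a round point at the Type I rate. Call $(y,t)$ a \emph{cap point} if $\Ric\ge\frac14R\,g$ at $(y,t)$. We need two more lemmas, proved in Section \ref{SGeom}.

\begin{lemma}\label{LmTrichotomy}
Suppose that $T<\infty$ and the flow is not spherical. Then the set $\cB$ of points of $\cS$ that are not cylindrical is open in $M$, and $\cB\ne M$. Each $x\in\cB$ satisfies $(T-t)R(x,t)\to\infty$.
\end{lemma}

\begin{lemma}\label{LmCaps}
There are $Q_0$ and $C$, depending only on $\cU$ and $\bar T$, with the following property. Let $Q\ge Q_0$. Then every admissible flow with a Type II singularity has a cap point $(y,t)$ with
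$$Q/C\le R(y,t)\le Q,\qquad t\le T-1/(CQ).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThmMain} and Corollary \ref{CorBryant}]
Let $\cG$ be $\cG_0$ minus the meager set in Theorem \ref{ThmMeager}. Take $g\in\cG$ with $T<\infty$, and suppose that its flow is not spherical. By Theorem \ref{ThmDichotomy}, every cylindrical point is nondegenerate. By Proposition \ref{PropNondeg}(1), such a point has a neighborhood disjoint from $\cB$. Since $\cS$ is closed, $\cB$ is closed. By Lemma \ref{LmTrichotomy} and the connectedness of $M$, the set $\cB$ is empty.

Cover the compact set $\cS$ by finitely many of the neighborhoods in Proposition \ref{PropNondeg}. The curvature is bounded outside their union. That proposition now gives the Type I bound and alternative (2). It also shows that
\begin{equation}\label{EqNoCaps}
\text{$R$ is bounded on the set of cap points of the flow.}
\end{equation}
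The Bryant soliton has $\Ric=\frac13R\,g$ at its tip, so it is not a blowup limit. In the spherical case, all blowup limits are round.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTypeII}]
Since $\cG$ is dense, it suffices to show that no $g\in\cG$ is a limit of metrics $g_i$ with Type II singularities at times $T(g_i)\le\bar T$. Suppose that it is. Then $T(g_i)\to T(g)\le\bar T$. The flow of $g$ is not spherical, because being spherical is an open condition.

Fix $Q\ge Q_0$, and apply Lemma \ref{LmCaps} to each $g_i$. The flows converge smoothly on compact subintervals of $[0,T(g))$. So the cap points subconverge to a cap point of the flow of $g$ with $R\ge Q/C$. As $Q$ is arbitrary, this contradicts \eqref{EqNoCaps}.
\end{proof}

\section{The geometry of regions of high curvature}\label{SGeom}

In this section, we prove Lemmas \ref{LmPersist}, \ref{LmGauge}, \ref{LmTrichotomy} and \ref{LmCaps}. Recall that a \emph{$\kappa$-solution} is a complete nonflat ancient Ricci flow, with bounded nonnegative curvature, that is noncollapsed at all scales. We use the following known facts.

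\begin{theorem}[Perelman {\cite[Theorem 12.1]{P}}, see also \cite{KL}; Brendle \cite{Br}]\label{ThmPB}
Let $(y_i,t_i)$ be points in admissible flows with $R(y_i,t_i)\to\infty$. After rescaling by $R(y_i,t_i)$, a subsequence of the pointed flows converges smoothly, backward in time from $t_i$, to an orientable $\kappa$-solution. This limit is one of the following:
\begin{enumerate}
\item a compact flow with positive sectional curvature;
\item the shrinking cylinder, or its quotient by $\iota$;
\item the Bryant soliton.
\end{enumerate}
\end{theorem}

In particular, where the curvature is large we have $|\Rm|\le CR$ and
$$|\nabla R^{-1/2}|+|\partial_tR^{-1}|\le C.$$
It follows that $\cS$ is closed, that the curvature is locally bounded on $M\setminus\cS$, and that $R(x,t)\ge c/(T-t)$ for $x\in\cS$ and $t$ near $T$. Case (1) occurs only if the flows are spherical for large $i$.

\subsection{The persistence of necks}

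\begin{proof}[Proof of Lemma \ref{LmPersist}]
We may assume that $\dt$ is small. If the lemma fails, there are examples with $\dt'\to0$, points $q_i\in\cC_{L_i-1}$, and first times $t_i\le t_S$ at which the $C^3$ distance at $q_i$ equals $\dt$. At that time, the scalar curvature at $\Phi_i(q_i)$ is comparable to $1/\rho_i$.

By Theorem \ref{ThmPB}, the flows rescaled by $1/\rho_i$ subconverge to a $\kappa$-solution, on a time interval that includes the initial time. After a translation in $z$, the maps $\Phi_i$ subconverge in $C^5$ near $q_i$ to a local isometry from $\bg$ into the initial slice. So the limit is not positively curved, and it is the cylinder or its quotient. Thus the pulled-back flows converge to $\bg(t)$ in $C^4$ near $q_i$, uniformly for $t\le t_i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LmGauge}]
Using an even cutoff, extend $g$ and $g'$ from $\cC_{L+2}$ to families of metrics on $\cC$ that are $C\dt_1$-close to $\bg(t)$. Consider the harmonic map heat flow $F_t:(\cC,g'(t))\to(\cC,g(t))$ with $F_0=\id$. When both families equal $\bg(t)$, the solution is the identity. The implicit function theorem in parabolic H\"older spaces therefore gives a unique solution that is $C^2$-close to the identity on $[0,t_S]$, if $\dt_1$ is small. Each $F_t$ is a diffeomorphism, and we let $\varphi_t$ be the restriction of $F_t^{-1}$ to $\cC_L$. Equivariance follows from uniqueness.
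\end{proof}

\subsection{The limit at a singular point}

\begin{proof}[Proof of Lemma \ref{LmTrichotomy}]
Consider the pointed time slices of the models (2) and (3) in Theorem \ref{ThmPB}, normalized so that $R=1$ at the base point. In the smooth pointed topology they form an arc, which we identify with $[0,2]$ as follows.
\begin{itemize}
\item The point $0$ is $\cC/\iota$, based on its core.
\item Along $(0,1)$, the base point moves from the core to infinity.
\item The point $1$ is the cylinder.
\item Along $(1,2]$, the base point comes in from infinity on the Bryant soliton, and reaches the tip at $2$.
\end{itemize}
Following the base point in the time $ds=R\,dt$ and renormalizing defines a continuous flow $\Upsilon_s$ on $[0,2]$. It fixes $0,1,2$ and moves every other point to the right.

Let $x\in\cS$, and use the time $ds=R(x,t)\,dt$, which tends to infinity as $t\to T$. Since the flow is not spherical, Theorem \ref{ThmPB} shows that $(M,R(x,t)g(t),x)$ is at distance $o(1)$ from a model $u(s)\in[0,2]$. Applying the theorem at the time $s+2$, we see that
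$$u(s+s')-\Upsilon_{s'}(u(s))\to0\quad\text{uniformly for }s'\in[0,2].$$

Let $c$ be a point that is not fixed. Choose $c_-<c<c_+$ with $\Upsilon_1(c_-)>c_+$. If $u(s)\ge c_-$ for some large $s$, then $u\ge c_+$ on $[s+1,s+2]$, and by iteration on $[s+1,\infty)$. So $c$ is not an accumulation value of $u$. The set of accumulation values is connected, and hence $u(s)$ converges to $0$, $1$ or $2$.

If the limit is $0$ or $1$, then $\partial_tR^{-1}(x,t)\to-1$. So $(T-t)R(x,t)\to1$, and $x$ is cylindrical. If the limit is $2$, then $\partial_tR^{-1}(x,t)\to0$, and so $(T-t)R(x,t)\to\infty$. Thus $\cB$ is the set of points with limit $2$.

Let $x\in\cB$, and write $R=R(x,t)$. There is $c>0$ such that, for $t$ near $T$, we have $|\partial_t\log R|\le cR$, and $\Ric\ge cR\,g$ on the ball of radius $R^{-1/2}$ about $x$. For $y$ in this ball,
$$\partial_t\log\big(R^{1/2}d_{g(t)}(x,y)\big)\le-cR/2$$
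in the sense of forward difference quotients. Hence $R^{1/2}d_{g(t)}(x,y)\to0$ uniformly for $y$ in a neighborhood of $x$, and this neighborhood lies in $\cB$.

If $\cB=M$, then finitely many such neighborhoods cover the connected manifold $M$. The diameter of $(M,R\,g(t))$ then tends to zero. This contradicts convergence to the Bryant soliton.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LmCaps}]
A flow with a Type II singularity is not spherical. Suppose that all its blowup limits are cylinders or their quotients. Then $\partial_tR^{-1}\le-\frac12$ wherever $R$ is large, so $R\le2/(T-t)$ at such points. This is a Type I bound. Hence the Bryant soliton occurs as a limit, and there are cap points with arbitrarily large $R$.

Now let $(y,t)$ be a cap point of a nonspherical admissible flow, with $R(y,t)\ge Q_0$. If $Q_0$ is large, Theorem \ref{ThmPB} shows that the flow near $(y,t)$ is close to the Bryant soliton, with $y$ at bounded distance from the tip. So there is a cap point at time $t-1/R(y,t)$ whose scalar curvature is within a factor $C$ of $R(y,t)$.

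Start from a cap point with $R>Q$, and repeat this step until $R\le Q$ for the first time. The process ends, since the curvature is bounded on the time interval in question and is less than $Q_0$ near $t=0$. The last point has $R\ge Q/C$. The preceding point has $R\le CQ$, so the last time step is at least $1/(CQ)$.
\end{proof}

\end{document}
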